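# The asymptotic size of the largest nearly regular induced subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(n,c)$ be the largest integer such that every $n$-vertex graph has an induced subgraph on at least $f(n,c)$ vertices whose maximum degree is at most $c$ times its minimum degree. Alon, Krivelevich and Sudakov proved that $n^{\Omega(\varepsilon^2/\ln(1/\varepsilon))}\le f(n,1+\varepsilon)\le O(n/\ln n)$ for small fixed $\varepsilon>0$. We determine $f(n,c)$ asymptotically for every fixed $c>1$. It equals $(\lambda(c)+o(1))\,n/\ln n$, where $\lambda(c)=2-2/c$ for $c\le2$ and $\lambda(c)=1+\ln(c/2)$ for $c\ge2$.

## 1. Introduction

A graph is *$c$-nearly regular* if its maximum and minimum degrees satisfy $\Delta\le c\delta$. Let $f(G,c)$ be the largest order of a $c$-nearly regular induced subgraph of $G$, and let $f(n,c)$ be the minimum of $f(G,c)$ over all $n$-vertex graphs.

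### Previous results

Alon, Krivelevich and Sudakov [1] proved the following for large $n$.

* $f(n,c)\ge n^{1-O(1/c)}$ for fixed $c\ge2.1$.
* $f(n,1+\varepsilon)\ge n^{\varepsilon^2/(250\ln(1/\varepsilon))}$ for small fixed $\varepsilon>0$.
* $f(n,c)\le 7cn/\log n$ for fixed $c\ge2$.
* For small fixed $\varepsilon$ and fixed $p$, every graph $G$ with at least $p\binom n2$ edges has $f(G,1+\varepsilon)\ge\frac12(\varepsilon/6)^{144\varepsilon^{-2}\ln(1/p)}\,n$.

They left open the problem of closing the gap between the bounds on $f(n,c)$. To my knowledge these have remained the best bounds for fixed $c>1$. Recent induced regularisation lemmas, such as [4, Lemma 3.1], reach only a large constant degree ratio, and they control the average degree of the subgraph rather than its order.

For $c=1$, which is a problem of Erdős, Fajtlowicz and Staton, the known bounds are $\Omega(\ln n)\le f(n,1)\le(\sqrt{2e}+o(1))\sqrt n$. The upper bound is due to Dyson and McKay [3]. We do not improve the bounds for $c=1$.

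### New results

Our main theorem gives the asymptotics for every fixed $c>1$, including the leading constant. Both its lower and its upper bound are new.

**Theorem 1.** *For every fixed $c>1$, as $n\to\infty$,*
$$
f(n,c)=(\lambda(c)+o(1))\frac n{\ln n},\qquad\text{where}\quad
\lambda(c)=\begin{cases}2-2/c,&1<c\le2,\\ 1+\ln(c/2),&c\ge2.\end{cases}
$$

The method also makes the bound of [1] for dense graphs polynomial in $\varepsilon$ and almost linear in $p$.

**Theorem 2.** *There is an absolute constant $c_0>0$ such that, for all $\varepsilon,p\in(0,1]$, every graph $G$ with $n\ge2$ vertices and at least $p\binom n2$ edges satisfies*
$$
f(G,1+\varepsilon)\ge c_0\,\frac{\varepsilon^3}{\ln(2/\varepsilon)}\cdot\frac{p}{\ln(2/p)}\cdot n .
$$

Finally, it gives a result with an additive error.

**Theorem 3.** *There is an absolute constant $C$ such that, for $1\le k\le n$, every $n$-vertex graph has an induced subgraph on exactly $k$ vertices with*
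$$
\Delta-\delta\le C\,(k^2/n+\sqrt k).
$$
*This is best possible up to a constant factor when $k\ge Cn^{2/3}(\ln n)^{1/3}$ and $n$ is large.*

### Method

We first look for vertex weights in $[0,1]$ such that every vertex of positive weight has its weighted degree in a prescribed window. Such weightings arise as critical points of an explicit function. As the window slides through all possible degrees, a minimax value of this function must fall by an amount linear in $n$. The rate at which it can fall is controlled by the total weight. Hence some window carries a weighting of large total weight (Section 2).

We round this weighting to a vertex set in Section 3 and deduce the lower bound of Theorem 1 in Section 4. Section 5 gives a matching random construction. Sections 6 and 7 prove Theorems 2 and 3.

**Notation.** We write $A$ for the adjacency matrix of a graph with vertex set $V$, and $\deg_U(i)$ for the number of neighbours of $i$ in $U$. For $a\in[0,1]^V$ we put $|a|=\sum_i a_i$. The Euclidean norm is $\|\cdot\|$. We use the standard inequalities of Hoeffding and Bernstein. We also use the Lovász local lemma [2]: if each event in a finite family has probability at most $p$ and is mutually independent of all but at most $d$ others, and $ep(d+1)\le1$, then with positive probability none of the events occurs.

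## 2. Nearly regular weightings

The following lemma is a finite-dimensional, one-parameter form of the saddle point principle. The idea is that of Rabinowitz's saddle point theorem [6] and of minimax values of functions that are quadratic at infinity [8]. We give a direct proof. Gradients are always taken with respect to $x$.

**Lemma 4.** *Let $J$ be an $n\times n$ diagonal matrix with diagonal entries $\pm1$. Let $g:\mathbb R\times\mathbb R^n\to\mathbb R$ be smooth, with $\partial_tg$ and $\nabla g$ bounded on $[t_0,t_1]\times\mathbb R^n$, and put*
$$
\Phi(t,x)=g(t,x)-\tfrac12x^{T}Jx .
$$
*Let $E>0$, and suppose that $g(t_0,x)\ge E$ and $g(t_1,x)\le0$ for all $x$. Let $\kappa:[t_0,t_1]\to[0,\infty)$ be continuous, and suppose that*
$$
-\partial_tg(t,x)\le\kappa(t)\quad\text{whenever }\nabla\Phi(t,x)=0\text{ and }\Phi(t,x)\le E .
$$
*Then $E\le\int_{t_0}^{t_1}\kappa(t)\,dt$.*

**Proof.** Fix $\eta>0$. The set
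$$
Z=\{(t,x)\in[t_0,t_1]\times\mathbb R^n:\ \Phi(t,x)\le E,\ -\partial_tg(t,x)\ge\kappa(t)+\eta\}
$$
is closed and contains no zero of $\nabla\Phi$. Also $\|\nabla\Phi\|\ge\|x\|-\sup\|\nabla g\|$. By compactness, $\|\nabla\Phi\|$ is bounded away from zero on $Z$. Since $\partial_tg$ is bounded, there is $\Lambda>0$ such that
$$
\partial_tg+\Lambda\|\nabla\Phi\|^2\ge-\kappa(t)-\eta\qquad\text{whenever }\Phi\le E. \tag{1}
$$

Consider the differential equation
$$
\dot x=\Lambda\nabla\Phi(t,x)=\Lambda(\nabla g(t,x)-Jx).
$$
Its right side is smooth and grows at most linearly in $x$. Solutions therefore exist on all of $[t_0,t_1]$ and depend continuously on the initial point.

Let $X_+$ and $X_-$ be the eigenspaces of $J$ for $+1$ and $-1$, and let a subscript $-$ denote orthogonal projection onto $X_-$. The solution with $x(t_0)=\xi\in X_-$ satisfies
$$
e^{-\Lambda(t_1-t_0)}x_-(t_1)=\xi+R(\xi),\qquad
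R(\xi)=\int_{t_0}^{t_1}\Lambda e^{-\Lambda(t-t_0)}\,(\nabla g(t,x(t)))_-\,dt .
$$
The map $R:X_-\to X_-$ is continuous, and $\|R\|\le\sup\|\nabla g\|$. By Brouwer's fixed point theorem there is $\xi\in X_-$ with $\xi=-R(\xi)$. (If $X_-=\{0\}$, take $\xi=0$.) The corresponding solution starts in $X_-$ and ends in $X_+$, so
$$
\Phi(t_0,x(t_0))\ge E,\qquad\Phi(t_1,x(t_1))\le0 .
$$

Let $t'$ be the last time at which $\Phi(t,x(t))=E$. Then $\Phi(t,x(t))\le E$ on $[t',t_1]$. The derivative of $\Phi(t,x(t))$ is the left side of (1). Integrating over $[t',t_1]$ gives
$$
E\le\int_{t'}^{t_1}(\kappa+\eta)\le\int_{t_0}^{t_1}\kappa+\eta(t_1-t_0).
$$
Now let $\eta\to0$. ∎

Fix a graph on $n$ vertices, a number $u>1$, and a smooth function $\varphi:\mathbb R\to[0,1]$ with compact support in $(1,u)$. Put
$$
\psi(z)=\int_{-\infty}^z\varphi,\qquad I=\int_{\mathbb R}\varphi .
$$
For $s>0$, call $a\in[0,1]^V$ an *$s$-equilibrium* if
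$$
a_i=\varphi(z_i)\ \text{ for all }i,\qquad\text{where } z_i=\frac{1+(Aa)_i}{s}.
$$
In particular, $s-1<(Aa)_i<us$ whenever $a_i>0$. Define the *value* and the *speed* of an $s$-equilibrium by
$$
\operatorname{val}(a)=\sum_i\psi(z_i)-\frac{a^TAa}{2s},\qquad
\operatorname{sp}(a)=\frac12\sum_ia_i\Bigl(z_i+\frac1s\Bigr).
$$

**Proposition 5.** *Let $0<E\le nI$, and let $\kappa:(0,\infty)\to[0,\infty)$ be continuous. Suppose that, for every $s>0$, every $s$-equilibrium of value at most $E$ has speed at most $\kappa(s)$. Then*
$$
E\le\int_{1/(2u)}^{n+2}\kappa(s)\,\frac{ds}s .
$$

**Proof.** Since $A$ is symmetric, the spectral theorem gives $A=BJB^T$, where $B$ is a real $n\times n$ matrix and $J$ is diagonal with entries $\pm1$.

Choose a smooth function $\tau:\mathbb R\to[\frac12,n+2]$ such that $\tau(y)=1+y$ on $[0,n]$, $0\le\tau'\le1$ everywhere, and $\tau'$ has compact support. For $t\in\mathbb R$ and $x\in\mathbb R^n$ put
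$$
s=e^t,\qquad y=\sqrt s\,Bx,\qquad g(t,x)=\sum_i\psi\bigl(\tau(y_i)/s\bigr).
$$
Take $t_0=-\ln(2u)$ and $t_1=\ln(n+2)$. Then $g(t_0,\cdot)\equiv nI$ and $g(t_1,\cdot)\equiv0$.

Writing $z_i=\tau(y_i)/s$ and $a_i=\varphi(z_i)\tau'(y_i)\in[0,1]$, we have
$$
\nabla g=s^{-1/2}B^Ta,\qquad
-\partial_tg=\sum_i\varphi(z_i)\Bigl(z_i-\frac{y_i\tau'(y_i)}{2s}\Bigr).
$$
Both are bounded on $[t_0,t_1]\times\mathbb R^n$.

Suppose that $\nabla\Phi(t,x)=0$. Then $x=s^{-1/2}JB^Ta$, and hence $y=BJB^Ta=Aa$. So every $y_i$ lies in $[0,n]$, which gives $\tau(y_i)=1+y_i$ and $\tau'(y_i)=1$. Thus $a$ is an $s$-equilibrium.

Since $x^TJx=a^TAa/s$, we have $\Phi(t,x)=\operatorname{val}(a)$. Since $y_i/s=z_i-1/s$, we have $-\partial_tg=\operatorname{sp}(a)$. The proposition follows from Lemma 4 applied with the function $t\mapsto\kappa(e^t)$. ∎

## 3. Rounding

We need a rounding error that does not depend on $n$. We round one binary digit at a time, as in Lovász, Spencer and Vesztergombi [5], and use the local lemma at each step.

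**Lemma 6.** *There are absolute constants $C_0$ and $D_0$ with the following property. Let $D\ge D_0$, and let $b\in[0,1]^V$ satisfy $(Ab)_i\le D$ for all $i\in\operatorname{supp}b$. Then there is $U\subseteq\operatorname{supp}b$ with $|U|\ge|b|$ and*
$$
|\deg_U(i)-(Ab)_i|\le C_0\sqrt{D\ln D}\le D\qquad\text{for all }i\in U .
$$

**Proof.** Put $C_0=1+6\sum_{j\ge1}\sqrt{(j+2)2^{-j}}$. Choose $D_0\ge2$ so that $C_0\sqrt{D\ln D}\le D$ for all $D\ge D_0$.

Choose $q\ge1$ with $2^q\ge|V|$. Round each entry of $b$ up to a multiple of $2^{-q}$, obtaining $b^{(q)}$. This preserves the support and changes each entry of $Ab$ by at most $1$.

For $j=q,\dots,1$ we pass from $b^{(j)}$, whose entries are multiples of $2^{-j}$ in $[0,1]$, to $b^{(j-1)}$ as follows. Pair up the vertices $i$ for which $2^jb^{(j)}_i$ is odd, leaving at most one unpaired. In each pair, add $2^{-j}$ to one entry and subtract $2^{-j}$ from the other. Add $2^{-j}$ to the unpaired entry, if there is one. The new entries are multiples of $2^{-(j-1)}$ in $[0,1]$. The support does not grow and the total weight does not decrease.

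We claim that the choices can be made so that
$$
|(Ab^{(j-1)})_i-(Ab^{(j)})_i|\le6\sqrt{(j+2)2^{-j}}\,\sqrt{D\ln D}
\qquad\text{for all }i\in S:=\operatorname{supp}b^{(j)}. \tag{2}
$$
Suppose this was achieved at all earlier steps. Then $(Ab^{(j)})_i\le2D$ on $S$. Every positive entry is at least $2^{-j}$, so the graph induced on $S$ has maximum degree at most $R=2^{j+1}D$.

Make the choices in the pairs independently and uniformly at random. For $i\in S$, the pairs change $(Ab^{(j)})_i$ by $2^{-j}Y_i$, where $Y_i$ is a sum of at most $R$ independent signs. By Hoeffding's inequality,
$$
\Pr\bigl(|Y_i|>\sqrt{8R\ln R}\bigr)\le2R^{-4}.
$$
Each pair affects $Y_i$ for at most $2R$ vertices $i\in S$. So each of these events is mutually independent of all but at most $2R^2$ others. As $R\ge8$, the local lemma gives a choice for which none of them occurs.

For this choice the left side of (2) is at most $2^{-j}(1+\sqrt{8R\ln R})\le4\cdot2^{-j}\sqrt{R\ln R}$. Since $\ln R\le(j+2)\ln D$, this proves (2).

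The final vector $b^{(0)}$ is the indicator of a set $U$, and summing the errors proves the lemma. ∎

The set $U$ in Lemma 6 induces a graph of maximum degree at most $2D$. It therefore contains an independent set of size at least $|U|/(2D+1)$. Independent sets are regular, so under the hypotheses of Lemma 6,
$$
|b|\le3D\,f(G,c)\qquad\text{for every }c\ge1. \tag{3}
$$

## 4. The lower bound in Theorem 1

Fix $c>1$ and put
$$
\theta=\min(c,2),\qquad v=\sqrt{c/\theta},\qquad u=\theta v,
$$
so that $uv=c$. On $[1,u]$ define $\varphi_0(z)=\min(1,\theta/z)$. Then $1/v\le\varphi_0\le1$ and
$$
\int_1^u\varphi_0=\theta-1+\theta\ln v=\frac\theta2\,\lambda(c).
$$
Fix $\eta\in(0,1)$. Choose a smooth $\varphi\ge0$ with compact support in $(1,u)$ such that $\varphi\le\varphi_0$ on $[1,u]$ and $I\ge(1-\eta)\theta\lambda(c)/2$. Let $u'<u$ be the largest point of its support, and put $c'=vu'<c$. The constants below depend only on $c$ and $\varphi$.

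Let $G$ have $n$ vertices, and put $F=f(G,c)$. Given an $s$-equilibrium $a$, define $b_i=a_i/\varphi_0(z_i)$ when $a_i>0$, and $b_i=0$ otherwise. Then $b\in[0,1]^V$ and $a\le b\le va$ coordinatewise. Hence
$$
s-1\le(Ab)_i\le c's\qquad\text{for all }i\in\operatorname{supp}b. \tag{4}
$$
On the support we have $z_i\ge1$ and $a_iz_i\le\theta b_i$. Therefore
$$
\operatorname{sp}(a)\le\frac\theta2\Bigl(1+\frac1s\Bigr)|b|. \tag{5}
$$

Since $c'<c$, there is a constant $s_*\ge D_0$ such that for all $s\ge s_*$,
$$
c's+C_0\sqrt{c's\ln(c's)}\le c\Bigl(s-1-C_0\sqrt{c's\ln(c's)}\Bigr).
$$
If $s\ge s_*$, then by (4) and Lemma 6 there is a $c$-nearly regular induced subgraph on at least $|b|$ vertices, so $|b|\le F$. If $s<s_*$, then (3) with $D=c's_*$ gives $|b|\le3c's_*F$.

Together with (5), this gives a constant $C$ such that every $s$-equilibrium satisfies
$$
\operatorname{sp}(a)\le\frac\theta2F\Bigl(1+\frac Cs\Bigr).
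$$
Proposition 5 with $E=nI$ now yields
$$
(1-\eta)\frac\theta2\lambda(c)\,n\le nI\le\frac\theta2F\int_{1/(2u)}^{n+2}\Bigl(1+\frac Cs\Bigr)\frac{ds}s=\frac\theta2F\,(\ln n+O(1)).
$$
Since $\eta$ was arbitrary, $f(n,c)\ge(\lambda(c)-o(1))\,n/\ln n$. ∎

## 5. The upper bound in Theorem 1

As in the construction of [1], we use levels of equal size with geometrically increasing degrees. There are two new ingredients. Within a level, we replace the cliques of [1] by long strips, in which the first vertices of any subset have at most about half the full degree. When $c<2$, we also add edges between levels.

### 5.1. The construction

Let $n$ be large and put
$$
L=\ln n,\quad w=\lceil L\rceil,\quad Q=w^2,\quad h=\frac{L-2\sqrt L}{Q},\quad D_j=e^{\sqrt L+jh}\quad(1\le j\le Q).
$$
Thus $h\to0$ and $D_Q=ne^{-\sqrt L}$. Let $\ell_j$ be the power of two in $[D_j,2D_j)$. Let $N$ be the least multiple of $w^2\ell_Q$ that is at least $n/Q$. Then $N=(1+o(1))n/Q$, and
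$$
K:=N/h=(1+o(1))\,n/\ln n .
$$
If $c<2$, put $\rho=1/\lambda(c)=c/(2c-2)>1$ and $\gamma=\rho^2-\rho$. If $c\ge2$, put $\gamma=0$.

The vertex set consists of disjoint *levels* $V_1,\dots,V_Q$, each of size $N$. Split $V_j$ into *strips* of size $w^2\ell_j$. Split each strip into *cells* of size $\ell_j$, numbered $1,\dots,w^2$.

Define a symmetric matrix $P=P_1+P_2$, diagonal included, as follows.

* If $x$ and $y$ lie in cells $r$ and $r'$ of the same strip of $V_j$, then
$$
P_1(x,y)=\frac{D_j}{\ell_jw^2}\max(0,\,w-|r-r'|).
$$
 Otherwise $P_1(x,y)=0$.
* If $x\in V_i$ and $y\in V_j$, then $P_2(x,y)=\gamma D_{\min(i,j)}/K$.

All entries of $P$ are $o(1)$. Join each pair of distinct vertices $x,y$ independently with probability $P(x,y)$.

Let $e(S,T)$ count the ordered adjacent pairs in $S\times T$, and let $P(S,T)$ be the sum of $P$ over $S\times T$. Consider $S\subseteq V_i$ and $T\subseteq V_j$, and write $D=D_{\min(i,j)}$. The rows of $P_1$ in level $j$ have sums at most $D_j$, so
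$$
P(S,T)\le(1+\gamma h)ND\le nD .
$$
The variable $e(S,T)$ is a sum of independent terms in $[0,2]$, and its variance is at most $2nD$. Its mean differs from $P(S,T)$ only by the diagonal terms, which total at most $n$. By Bernstein's inequality, it deviates from its mean by more than $n\sqrt D$ with probability $e^{-\Omega(n)}$.

There are at most $Q^24^N=e^{o(n)}$ choices of $i,j,S,T$. We may therefore fix an outcome $G$ such that
$$
|e(S,T)-P(S,T)|\le2n\sqrt{D_{\min(i,j)}}\le\zeta KD_{\min(i,j)}
\quad\text{for all }S\subseteq V_i,\ T\subseteq V_j, \tag{6}
$$
where $\zeta=2(n/K)e^{-\sqrt L/2}$. Note that $\zeta w^k\to0$ for every fixed $k$.

We will show that $f(G,c)\le(\lambda(c)+o(1))K$. This suffices, because $G$ has $QN\ge n$ vertices and deleting vertices cannot increase $f(G,c)$.

### 5.2. Degrees in an induced subgraph

Let $U$ induce a $c$-nearly regular subgraph, with minimum degree $\delta$ and maximum degree $\Delta$. All error terms below are uniform in $U$.

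Call level $j$ *heavy* if $|U\cap V_j|\ge K/w^3$. Put $U_j=U\cap V_j$ if $j$ is heavy, and $U_j=\emptyset$ otherwise. Let $U'=\bigcup_jU_j$ and $m=|U'|/K$. Then $|U|\le(m+1/w)K$, so it is enough to prove
$$
m\le\lambda(c)+o(1).
$$
We may assume that some level is heavy. Let $i$ be the lowest heavy level.

**The minimum degree.** Order each strip by cell number, breaking ties arbitrarily. From each strip of $V_i$ take the first $\ell_i$ vertices of $U$, or all of its vertices in $U$ if there are fewer. Call the resulting set $S$. Then $|S|\ge|U_i|/w^2\ge K/w^5$.

Let $x\in S$. Fewer than $\ell_i$ vertices of $U$ lie in earlier cells of its strip, and they contribute at most $D_i/w$ to $P_1(\{x\},U)$. Its own cell and the later cells contribute at most $(D_i/w^2)\cdot w(w+1)/2$. Also $P_2(\{x\},U)\le\gamma D_i|U|/K$. Thus
$$
P(\{x\},U)\le D_i\bigl(\tfrac12+\gamma m+o(1)\bigr).
$$
Summing (6) over the levels gives $e(S,U)\le P(S,U)+Q\zeta KD_i$, and the last term is $o(D_i|S|)$. Since $\delta\le e(S,U)/|S|$, we obtain
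$$
\delta\le D_i\bigl(\tfrac12+\gamma m+o(1)\bigr). \tag{7}
$$

**Edge counts.** For each strip of $V_j$ and each set of $w$ consecutive integers meeting $\{1,\dots,w^2\}$, form a *block* consisting of the cells of that strip with those numbers. There are at most $(1+1/w)N/\ell_j$ blocks, and each vertex of $V_j$ lies in exactly $w$ of them. Two vertices in cells $r,r'$ of one strip lie together in exactly $\max(0,w-|r-r'|)$ blocks. By Cauchy–Schwarz,
$$
P_1(U_j,U_j)=\frac{D_j}{\ell_jw^2}\sum_{\text{blocks }W}|U_j\cap W|^2\ge\frac{D_j|U_j|^2}{(1+1/w)N}. \tag{8}
$$
For heavy $j$ this is at least $KD_j/(2w^6)$, since $K\ge N$. So the error in (6) for any pair $(U_j,U_{j'})$ is at most $2\zeta w^6P(U_j,U_j)$. As $Q\zeta w^6\to0$, it follows that
$$
e(U_j,U_j)\ge(1-o(1))P(U_j,U_j),\qquad e(U',U')\ge(1-o(1))P(U',U'). \tag{9}
$$

### 5.3. The case $c\ge2$

Here $\gamma=0$. For every heavy $j$, (7), (8) and (9) give
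$$
(1-o(1))\frac{D_j|U_j|}N\le\frac{e(U_j,U_j)}{|U_j|}\le\Delta\le c\delta\le\Bigl(\frac c2+o(1)\Bigr)D_i .
$$
Hence $|U_j|/N\le(1+o(1))\min\bigl(1,\frac c2e^{-(j-i)h}\bigr)$ for all $j\ge i$. Therefore
$$
m=h\sum_{j\ge i}\frac{|U_j|}N\le(1+o(1))\Bigl(h+\int_0^\infty\min\bigl(1,\tfrac c2e^{-x}\bigr)\,dx\Bigr)=1+\ln\frac c2+o(1).
$$

### 5.4. The case $1<c<2$

Define a step function $\mu$ on $[0,\infty)$ by
$$
\mu(x)=|U_j|/N\quad\text{for }(j-i)h\le x<(j-i+1)h,\quad i\le j\le Q,
$$
and $\mu(x)=0$ for larger $x$. Put $M(x)=\int_x^\infty\mu$, so that $M(0)=m$.

On the interval belonging to level $j$ we have $D_j\ge e^{-h}D_ie^x$. By (8) and the definition of $P_2$,
$$
P(U',U')\ge(1-o(1))KD_i\,\mathcal E, \tag{10}
$$
where
$$
\mathcal E=\int_0^\infty e^x\mu(x)^2\,dx+\gamma\int_0^\infty\!\!\int_0^\infty e^{\min(x,y)}\mu(x)\mu(y)\,dx\,dy .
$$
Since $e^{\min(x,y)}=1+\int_0^{\min(x,y)}e^t\,dt$, the double integral equals $m^2+\int_0^\infty e^xM^2$.

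We have $(M^2)'=-2\mu M$ outside a finite set, and $M$ vanishes for large $x$. Integration by parts gives $2\int_0^\infty e^x\mu M=m^2+\int_0^\infty e^xM^2$. Consequently
$$
0\le\int_0^\infty e^x(\mu-\rho M)^2=\int_0^\infty e^x\mu^2+(\rho^2-\rho)\int_0^\infty e^xM^2-\rho m^2 .
$$
As $\gamma=\rho^2-\rho$, this says that $\mathcal E\ge(\rho+\gamma)m^2=\rho^2m^2$. By (9) and (10),
$$
\Delta\ge\frac{e(U',U')}{Km}\ge(1-o(1))D_i\rho^2m .
$$
Combining this with $\Delta\le c\delta$ and (7) gives
$$
(\rho^2-c\gamma-o(1))\,m\le\frac c2+o(1).
$$
Finally, $\rho^2-c\gamma=\rho\,(c-(c-1)\rho)=\rho c/2$. Hence $m\le1/\rho+o(1)=\lambda(c)+o(1)$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Put $\beta=pn/4$, so that $G$ has at least $\beta n$ edges. Repeatedly deleting vertices of degree less than $\beta$ leaves a nonempty induced subgraph $H$ of minimum degree at least $\beta$. We consider equilibria of $H$, with $u=1+\varepsilon/2$ and with $\varphi$ chosen so that $I\ge\varepsilon/4$.

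Let $F=f(G,1+\varepsilon)$ and $s_*=C_1\varepsilon^{-2}\ln(2/\varepsilon)$. Choose the absolute constant $C_1$ so large that $s_*\ge D_0$ and
$$
1+C_0\sqrt{2s\ln(2s)}\le\varepsilon s/10\qquad\text{for all }s\ge s_* .
$$
Let $a$ be an $s$-equilibrium. If $s\ge s_*$, Lemma 6 with $D=2s$ gives a set of at least $|a|$ vertices whose induced degrees lie between $(1-0.1\varepsilon)s$ and $(1+0.6\varepsilon)s$. It induces a $(1+\varepsilon)$-nearly regular graph, so $|a|\le F$. If $s<s_*$, we apply (3) with $D=2s_*$. In both cases
$$
|a|\le R:=6s_*F .
$$

Put $E=I\beta/4$, so that $\varepsilon pn/64\le E\le|V(H)|\,I$. It suffices to prove
$$
E\le2R\,(2+\ln(32/p)). \tag{11}
$$
We may assume $R<E$, as (11) is trivial otherwise.

Suppose that an $s$-equilibrium has $|a|\ge16s/p=4sn/\beta$. The entries of $Aa$ sum to at least $\beta|a|$, and each is at most $|a|$. The entries smaller than $2s$ contribute at most $2sn\le\beta|a|/2$. So at least $\beta/2$ entries are at least $2s$, and for these $\psi(z_i)=I$. Also $a^TAa\le2s|a|$. Hence
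$$
\operatorname{val}(a)\ge I\beta/2-|a|\ge2E-R>E .
$$
Thus every $s$-equilibrium of value at most $E$ has $|a|\le\min(16s/p,\,R)$.

If $a_i>0$, then $1/s\le z_i<2$, so $\operatorname{sp}(a)\le2|a|$. Moreover $z_i>1$, so a nonzero equilibrium has $s\le1+|a|\le2R$. We may therefore apply Proposition 5 with
$$
\kappa(s)=2\min\bigl(16s/p,\ R,\ 2R^2/s\bigr).
$$
Since $\int_0^\infty\kappa(s)\,ds/s=2R(2+\ln(32/p))$, this proves (11). ∎

## 7. Proof of Theorem 3

**Existence.** The statement is trivial for $k>n/8$, so assume $k\le n/8$. Put $w=9k^2/n$. Choose a smooth $\varphi:\mathbb R\to[0,1]$ with compact support in $(0,w)$ and with $I=\int\varphi\ge w/2$. Let $\psi(z)=\int_{-\infty}^z\varphi$. With $B$, $J$ and $\tau$ as in the proof of Proposition 5, put
$$
g(t,x)=\sum_i\psi\bigl(\tau((Bx)_i)-t\bigr),\qquad t_0=-w,\quad t_1=n+2 .
$$
Then $g(t_0,\cdot)\equiv nI$ and $g(t_1,\cdot)\equiv0$, and the first derivatives of $g$ are bounded.

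Write $y=Bx$ and $a_i=\varphi(\tau(y_i)-t)\tau'(y_i)$. As before, $\nabla\Phi=0$ implies $y=Aa\in[0,n]^V$. At such a point,
$$
a_i=\varphi(1+(Aa)_i-t),\qquad-\partial_tg=|a| .
$$

Suppose that $|a|<k$ at every such point. If $a\ne0$, then $t<1+|a|\le2k$. So Lemma 4 applies with $E=nI$ and with the function $\kappa$ that equals $k$ for $t\le2k$, equals $0$ for $t\ge3k$, and is linear in between. It gives
$$
nw/2\le k(w+3k)\le nw/8+3k^2 .
$$
Thus $w\le8k^2/n$, a contradiction.

Hence there is $a\in[0,1]^V$ with $|a|\ge k$ such that $Aa$ varies by at most $w$ on $\operatorname{supp}a$. The vector $b=ka/|a|$ has the same property, and $|b|=k$.

Round $b$ by the procedure in the proof of Lemma 6, but make the choices in the pairs using Spencer's theorem [7]. That theorem states that a matrix with entries in $[-1,1]$ and at most $r$ rows and $r$ columns has a signing of its columns for which all row sums are $O(\sqrt r)$ in absolute value.

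The initial rounding adds less than $1$ to the total weight, and all the unpaired entries together also add less than $1$. The total weight thus stays in $[k,k+2)$, so the support at step $j$ has at most $(k+2)2^j$ vertices. Apply Spencer's theorem to the matrix with a row for each vertex $i$ of the support, a column for each pair $(v,v')$, and entries $A_{iv}-A_{iv'}$. The error at step $j$ is then $O(\sqrt{k2^{-j}})$, and the total error is $O(\sqrt k)$.

We obtain a set of $k$ or $k+1$ vertices whose induced degrees differ by at most $w+O(\sqrt k)$. Deleting one vertex if necessary proves the bound.

**Sharpness.** We use an inhomogeneous random graph of the kind used in [1, 3]. On $\{1,\dots,n\}$, join $i$ and $j$ independently with probability $(i+j)/(2n)$. For a $k$-set $U$, let $T_-$ and $T_+$ consist of its $\lfloor k/3\rfloor$ smallest and largest elements, and put
$$
Y_U=\sum_{j\in T_+}\deg_U(j)-\sum_{i\in T_-}\deg_U(i).
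$$
For $i\in T_-$ and $j\in T_+$ we have $j-i\ge k/3$, and the expected degrees of $j$ and $i$ differ by $(k-2)(j-i)/(2n)$. So $\mathbb EY_U=\Omega(k^3/n)$.

The variable $Y_U$ is a sum of fewer than $k^2$ independent terms, each with range of length at most $2$. By Hoeffding's inequality,
$$
\Pr\bigl(Y_U<\tfrac12\mathbb EY_U\bigr)\le e^{-\Omega(k^4/n^2)} .
$$
This is less than $n^{-k}$ when $k\ge Cn^{2/3}(\ln n)^{1/3}$ and $C$ is large. By the union bound, there is a graph in which every $k$-set $U$ induces a subgraph with $\Delta-\delta\ge Y_U/\lfloor k/3\rfloor=\Omega(k^2/n)$. In this range $k^2/n\ge\sqrt k$, so the bound is sharp up to a constant factor. ∎
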